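# Allen–Cahn Minimizers with a Singular Three-Phase Cone at Infinity in Dimension Seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a smooth triple-well potential $W:\mathbb R^3\to[0,\infty)$, with nondegenerate wells and unique heteroclinic connections, and a one-parameter family of solutions $U:\mathbb R^7\to\mathbb R^3$ of $\Delta U=\nabla W(U)$. These solutions minimize energy under all compactly supported perturbations and are invariant in no direction. Their blowdowns converge to a cone made of three curved sheets. The three-phase analogue of Savin's theorem is therefore false in dimension seven, where the scalar theorem still holds.

## 1. Introduction

This paper concerns entire solutions $U:\mathbb R^n\to\mathbb R^m$ of
$$\Delta U=\nabla W(U)\tag{1.1}$$
that are *local minimizers* of
$$E(u,\Omega)=\int_\Omega \tfrac12|\nabla u|^2+W(u)\,dx .$$
This means that $E(U,K)\le E(v,K)$ whenever $K$ is compact and $v\in H^1_{loc}$ equals $U$ off $K$. The potential is smooth and has the following properties.

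* **(H1)** $W\ge0$ vanishes exactly at three points $p_1,p_2,p_3$, where $D^2W>0$.
* **(H2)** $u\cdot\nabla W(u)\ge0$ for large $|u|$.
* **(H3)** The least energies $c_{ij}$ of one-dimensional transitions between $p_i$ and $p_j$ satisfy the strict triangle inequalities. Each is attained by a heteroclinic that is unique up to translation.

For $n=m=2$, Sandier and Sternberg [21] proved under these hypotheses that every limit of the blowdowns $U_R(x)=U(Rx)$ is a constant, a flat two-phase map, or a triple junction. For the scalar double-well equation, Savin [22] proved that local minimizers are one-dimensional when $n\le7$. The two results suggest that, for three wells and $n\le 7$, every local minimizer should depend on at most two variables. We show that this is false.

Write $x=(x_1,x_2,x_3)\in\mathbb R^2\times\mathbb R^2\times\mathbb R^3$ and $r=|x|$, and put
$$(m_1,m_2,m_3)=(1,1,2),\qquad s_i=\frac{|x_i|}{\sqrt{m_i}},\qquad S_i=\{s_i>s_j\text{ for all }j\ne i\}.$$
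The three cones $S_i$ are separated by the sheets $\Sigma_k=\{s_i=s_j\ge s_k\}$, which meet along $\Gamma=\{s_1=s_2=s_3\}$. Let $\Sigma$ be the union of the sheets and let $p_1,p_2,p_3$ be the standard basis of $\mathbb R^3$. Define
$$\mathbf n(v)=\frac{\sum_i e^{v_i/2}p_i}{(\sum_i e^{v_i})^{1/2}}\quad(v\in\mathbb R^3),\qquad U_0=\mathbf n(s_1,s_2,s_3).$$

**Theorem 1.1.** *There is a smooth $W:\mathbb R^3\to[0,\infty)$ satisfying (H1)–(H3), with $c_{12}:c_{13}:c_{23}=2:\sqrt3:\sqrt3$, for which (1.1) has a family of distinct bounded local minimizers $U^\lambda:\mathbb R^7\to\mathbb R^3$, $\lambda\in\mathbb R$. Each $U=U^\lambda$ satisfies*
$$|U(x)-U_0(x)|\to0\qquad\text{as }|x|\to\infty .\tag{1.2}$$
*In particular $U_R\to\sum_ip_i\mathbf 1_{S_i}$ in $L^1_{loc}$ as $R\to\infty$, and $U$ is invariant under translation in no direction.*

**Remark 1.2.** The potential is specially designed, and its target is $\mathbb R^3$ rather than $\mathbb R^2$. We do not know whether seven is the lowest dimension in which such solutions exist.

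Theorem 1.1 will follow from an inequality valid for perturbations of any size.

**Theorem 1.3.** *For the same $W$ there are constants $c,C>0$ and a smooth Lipschitz map $\bar u$, depending only on $(s_1,s_2,s_3)$, with $|\bar u|\le2$ and $\bar u-U_0\to0$ at infinity, such that the following holds. For every $R$ and every Lipschitz $u$ with $|u|\le2$ and $u=\bar u$ outside $B_R$,*
$$E(u,B_R)-E(\bar u,B_R)\ \ge\ c\int\frac{1+r+\operatorname{dist}(x,\Sigma)^2}{(1+r)^3}\,|u-\bar u|^2\,dx-C.\tag{1.3}$$

Junction solutions of (1.1) were first found in symmetry classes [6, 14]. Minimizing planar triple junctions are due to Sandier and Sternberg [21] and to Alikakos and Geng [3]. Geng then proved uniqueness of their blowdown [12] and classified the planar minimizers for a particular quartic potential [13]. Alikakos, Fusco and Geng [2] have treated a planar four-phase junction, and they discuss the expected correspondence between minimal cones and entire minimizers. In all of these works the limiting interfaces are flat. The same is true of the layered solutions of [1], which rely on non-uniqueness of the heteroclinic.

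Curved cones occur for the scalar equation from dimension eight on. Pacard and Wei [20] constructed stable solutions asymptotic to them, and Liu, Wang and Wei [17] obtained minimizers. Their proof of minimality rests on the ordering of solutions, which has no counterpart for three phases. Related singular cones for sharp interfaces include the capillary cones of [10] in $\mathbb R^8$ and the nonlocal Lawson cone of [19] in $\mathbb R^7$.

Minimality of the cone $\Sigma$ would not by itself give Theorem 1.1. Through $\Gamma$-convergence [4] it only says that minimizers in $B_R$ resemble $\Sigma$ at scale $R$. They could still resolve the vertex at an intermediate scale, and every entire limit could then be flat. Inequality (1.3) excludes this, because its error stays bounded while the energies are of order $R^6$.

In Section 2 we define $W$ so that the energy is a sum of nonnegative terms and a linear term. Its restriction to the unit sphere, and the profile $\mathbf n$, come from the sigma models of domain wall junctions in the physics literature; see [9]. A different identity of this type is used in [13]. In Section 3 we construct $\bar u$ by matched expansions, in the spirit of [20] but with a junction.

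In Section 4 we prove both theorems by a relative energy argument (compare [11]). It rests on a nonlinear Hardy inequality, which is the main new tool and is proved in Section 5. There we calibrate $\Sigma$ with room to spare, combining paired calibrations [5, 15] with sub-calibrations [8], and then average over random translations. The underlying formula for the maximum of Gumbel variables is classical [18], and is used to round relaxed partitions in [7].

## 2. The potential and its planar triple junction

Throughout, $(i,j,k)$ is a permutation of $(1,2,3)$, taken cyclic when orientation matters. *Invariant* and *equivariant* refer to the group $O(2)\times O(2)\times O(3)$. We write $s_*=\max_i s_i$, $d_i=s_*-s_i$ and $d^*=\max_id_i$. Note that
$$\nabla s_i\cdot\nabla s_l=\delta_{il}/m_i,\qquad\Delta s_i=1/s_i,\qquad s_*\le r\le2s_* .\tag{2.1}$$

### 2.1. Definition of the potential

Fix a smooth $\omega>0$ on $\mathbb R^3$ with $\omega\le|u|^{-2}$, and with equality for $|u|\ge\frac12$. Fix a smooth nonincreasing $\mathsf f\ge0$ on $\mathbb R$ whose zero set is $[-\frac14,\infty)$. Set
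$$\psi_i=\tfrac14\omega(u)u_i^2,\qquad b_i=\nabla\psi_i,\qquad V=\Lambda\Big((|u|^2-1)^2+\sum_i\mathsf f(u_i)\Big),$$
$$W=\sum_i\frac{|b_i|^2}{2m_i}+V.$$
The constant $\Lambda\ge1$ will be fixed in Section 5. The function $V$ vanishes on the spherical triangle $T=\{|u|=1,\ u_1,u_2,u_3\ge0\}$.

Put $\rho_i=u_i^2/|u|^2$. For $|u|\ge\frac12$ we have $b_i=\frac{u_i}{2|u|^2}\big(p_i-\frac{u_iu}{|u|^2}\big)$. Hence, for arbitrary vectors $a_i$,
$$\sum_ib_i=0,\qquad b_i\cdot u=0,\qquad\Big|\sum_ib_i\otimes a_i\Big|^2=\frac1{4|u|^2}\sum_{i<j}\rho_i\rho_j|a_i-a_j|^2.\tag{2.2}$$

Define $M(u)=\sum_ib_i(u)\otimes\nabla s_i$ and $\mathbf e(u)=\nabla u-M(u)$. The first relation in (2.1) gives
$$\tfrac12|\nabla u|^2+W(u)=\tfrac12|\mathbf e(u)|^2+V(u)+\sum_i\nabla(\psi_i(u))\cdot\nabla s_i.\tag{2.3}$$
We have $\partial\mathbf n/\partial v_i=b_i(\mathbf n)$. Thus, for a map $v$ and for $w=\varrho\hat w$ with $\varrho=|w|\ge\frac12$,
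$$\mathbf e(\mathbf n(v))=\sum_ib_i\otimes\nabla(v_i-s_i),\qquad
\mathbf e(w)=\hat w\otimes\nabla\varrho+\varrho\,\mathbf e(\hat w)+(\varrho-\varrho^{-1})M(\hat w).\tag{2.4}$$
In particular $\mathbf e(U_0)=0$.

These identities also hold on $\mathbb R^3$ with the linear functions $s_i=X_i/\sqrt{m_i}$. In that case the last term of (2.3) is a divergence, so $\mathbf n(s)$ solves (1.1). Write $X=y+\tau\mathbf a$ with $\mathbf a=\frac12(1,1,\sqrt2)$ and $y\perp\mathbf a$. Then $\mathbf n(s)=Y(y)$ depends only on $y$, and $Y$ is a planar triple junction.

Put
$$c_k=\tfrac14\big(m_i^{-1}+m_j^{-1}\big)^{1/2},\qquad t_k=\frac{s_i-s_j}{4c_k},\qquad\nu_k=\nabla t_k,$$
so that $|\nu_k|=1$ and $\sum_k c_k\nu_k=0$. Let $(t_k,\sigma_k)$ be the orthonormal coordinates in the $y$-plane in which the $k$-th ray $\{s_i=s_j\ge s_k\}$ is $\{t_k=0,\ \sigma_k\ge0\}$. In a sector around this ray, $Y-\zeta^k(t_k)$ and its derivatives decay exponentially in $|y|$, where
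$$\zeta^k=\sin\vartheta\,p_i+\cos\vartheta\,p_j,\qquad\vartheta'=c_k\sin2\vartheta,\qquad\vartheta(0)=\pi/4.$$
We drop the index $k$ when it is clear. Observe that $\int|\zeta'|^2=c_k$ and $\int t|\zeta'|^2=0$.

### 2.2. The linearized operators

Let $\mathcal L_k=\partial_t^2-D^2W(\zeta^k)$ and $\mathcal L=\Delta_y-D^2W(Y)$. By (2.3), the second variation at $u=\zeta^k$ or $u=Y$ is
$$\mathcal Q(\phi)=\int|\nabla\phi-DM(u)\phi|^2+8\Lambda(u\cdot\phi)^2.\tag{2.5}$$

**Lemma 2.1.** *$W$ satisfies (H1)–(H3), with $c_{ij}=c_k$ and with (H2) valid for $|u|\ge2$. The operator $-\mathcal L_k$ has kernel $\mathbb R\zeta'$ and a spectral gap. It has a continuous inverse on the Schwartz functions orthogonal to $\zeta'$.*

*Proof.* By (2.2), $W=\frac1{8|u|^2}\sum_{i<j}(m_i^{-1}+m_j^{-1})\rho_i\rho_j+V$ for $|u|\ge\frac12$. Also $V>0$ for $|u|\le\frac12$ and at the points $-p_i$. This gives (H1) and (H2).

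Apply (2.3) to a function of $t_k$ joining $p_j$ to $p_i$. Its energy is at least $c_k$, with equality exactly when $\mathbf e=0$ and $V=0$. Since $\mathbf e\,\nabla s_k=-b_k/m_k$, equality forces $|u|=1$ and $b_k(u)=0$. Then $u_k\equiv0$ by continuity, and $u$ is a translate of $\zeta^k$. This proves (H3).

Likewise, $\mathcal Q(\phi)=0$ forces $\zeta\cdot\phi=0$ and $Db_k(\zeta)\phi=\frac12\phi_kp_k=0$. Thus $\phi=f\zeta'$, and then $f'=0$. The remaining assertions follow because $D^2W(\zeta)$ is uniformly positive for large $|t|$. ∎

Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.

**Lemma 2.2.** *Let $F:\mathbb R^2\to\mathbb R^3$ be a Schwartz function with $\int F\cdot\nabla Y\,dy=0$. Then $\mathcal L\phi=F$ has a solution*
$$\phi=\phi^0+\sum_k\alpha_k\chi(\sigma_k)(\zeta^k)'(t_k),$$
*where the Schwartz function $\phi^0$ and the numbers $\alpha_k$ depend linearly and continuously on $F$.*

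*Proof.* Write a test function as $\phi=fY+\sum_i h_ib_i(Y)$. Linearizing (2.4) and using (2.2) and (2.5), we get
$$|\phi|^2=f^2+\tfrac14\sum_{i<j}Y_i^2Y_j^2(h_i-h_j)^2,\qquad
\mathcal Q(\phi)\ge c\int f^2+\sum_{i<j}Y_i^2Y_j^2|\nabla(h_i-h_j)|^2 .$$
In the bi-Lipschitz coordinates $t'=s_i-s_j$, $\sigma'=\max(s_i,s_j)-s_k$, the weight $Y_i^2Y_j^2$ is comparable to $e^{-|t'|}\min(1,e^{2\sigma'})$.

Subtract from each $h_i$ its mean on the unit disc. This changes $\phi$ by $a\cdot\nabla Y$ for some $a\in\mathbb R^2$. Poincaré's inequality in $t'$ and Hardy's inequality in $\sigma'$ then give
$$\int\frac{|\phi-a\cdot\nabla Y|^2}{1+|y|^2}\le C\mathcal Q(\phi).$$
By the Riesz theorem there is a solution of $\mathcal L\phi=F$, linear and continuous in $F$, with $\int|\phi|^2(1+|y|^2)^{-1}<\infty$. By elliptic estimates, $\phi$ and its derivatives grow at most polynomially.

Far from the rays we have $\Delta|\phi|\ge c|\phi|-|F|$. So $\phi$ decays rapidly in closed sectors containing no ray. Cut $\phi$ off to a narrow sector around the $k$-th ray, away from the origin, and call the result $\tilde\phi$. Then $(\partial_\sigma^2+\mathcal L_k)\tilde\phi$ is Schwartz.

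The part of $\tilde\phi$ orthogonal to $\zeta'$ is Schwartz, by the Fourier transform in $\sigma$ and the spectral gap. The coefficient of $\zeta'$ has a Schwartz second derivative, so for $\sigma>0$ it equals $\alpha_k+\beta_k\sigma$ up to a rapidly decaying term. The weighted bound gives $\beta_k=0$. Continuity follows from the closed graph theorem. ∎

## 3. Construction of an approximate solution

We return to $\mathbb R^7$ and put $X=(|x_1|,|x_2|,|x_3|)$. Near $\Gamma$, invariant functions are functions of $(y,\tau)$, and
$$\Delta=\Delta_X+\sum_l m_lX_l^{-1}\partial_{X_l}.$$
On $\Gamma$ the drift in this formula is parallel to $\mathbf a$. Near $\Sigma_k$, the function $t=t_k$ is the signed distance to $\{s_i=s_j\}$. We write $x=z+t\nu(z)$ with $z$ on this hypersurface. By (2.1),
$$\Delta t=-t/(s_is_j).\tag{3.1}$$
Thus $\Sigma_k$ is minimal, and its Jacobi operator is $J=\Delta_{\Sigma_k}+s_*^{-2}$.

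A smooth function on a cone, defined for large $r$, belongs to $\mathcal S_q$ if
$$|\nabla^lf|\le C_{l,\epsilon}\,r^{-q-l+\epsilon}\qquad\text{for all }l\ge0,\ \epsilon>0.$$
Unknowns and data below are invariant, and vector fields are equivariant.

### 3.1. The Jacobi problem

**Lemma 3.1.** *Given $g_k\in\mathcal S_{q+1}(\Sigma_k)$ and a function $\mathcal F(\tau)\in\mathcal S_q$ with values in the $y$-plane, there is a vector field $h\in\mathcal S_{q-1}(\mathbb R^7)$ whose normal components $f_k=h\cdot\nu_k$ satisfy*
$$Jf_k=g_k\ \text{ on }\Sigma_k,\qquad\sum_kc_k(\partial_{\sigma_k}f_k)\nu_k=\mathcal F\ \text{ on }\Gamma.$$
*For zero data there is also a solution $h^0$, homogeneous of some degree $\gamma\in(-2,-1)$, whose normal components do not all vanish.*

*Proof.* **1.** We first find the $f_k$, subject to $\sum c_kf_k=0$ on $\Gamma$. Subtracting functions $\beta_k(\tau)\sigma_k$, cut off to a conical neighborhood of $\Gamma$, we may assume $\mathcal F=0$. We may also assume that $g_k=0$ for small $r$.

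With $\varsigma=\log r$ we have $r^2J=\partial_\varsigma^2+4\partial_\varsigma-\mathcal A$, where $\mathcal A=-\Delta-r^2/s_*^2$ acts on the three links. The two junction conditions are the essential and natural boundary conditions of the form
$$\sum_k c_k\int|\nabla f_k|^2-(r^2/s_*^2)f_k^2 .$$
So $\mathcal A$ is self-adjoint with discrete spectrum.

On the spectral subspace where $\mathcal A$ is sufficiently large, solve by convolution with
$$-\tfrac12(\mathcal A+4)^{-1/2}\exp\big(-2\varsigma-|\varsigma|\sqrt{\mathcal A+4}\big).$$
Each of the finitely many other modes gives an ordinary differential equation with constant coefficients. Factor it, and integrate each factor from $+\infty$ if its root has real part greater than $1-q$, and from the left otherwise. This bounds all $\varsigma$-derivatives of $f$ in $L^2$ of the links by $Cr^{1-q+\epsilon}$. The equation then bounds the angular derivatives, so $f_k\in\mathcal S_{q-1}$.

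**2.** On $\Sigma$ we have $r^2/s_*^2\le4$, with equality only on $\Gamma$. On $\Sigma_1\cup\Sigma_2$ we have $r^2/s_*^2>3$ almost everywhere. Testing with $(f_1,f_2,f_3)=(1,-1,0)$, we see that the first eigenvalue $\lambda_1$ of $\mathcal A$ lies in $(-4,-3)$. It gives a homogeneous solution of degree $\gamma=-2+\sqrt{4+\lambda_1}$.

**3.** It remains to extend the $f_k$ to a vector field. On $\Gamma$ we have $f_k=h_\Gamma(\tau)\cdot\nu_k$ for some vector $h_\Gamma$. Let $\mu_k$ be the direction of the $k$-th ray. No two of these are parallel, so there are matrices $A_k$ with $A_k\mu_l\cdot\nu_l=\delta_{kl}$. Extend $f_k$ smoothly across $\Gamma$ within $\mathcal S_{q-1}$, and near $\Gamma$ set
$$h=h_\Gamma(\tau)+\sum_k\frac{f_k(\sigma_k,\tau)-f_k(0,\tau)}{\sigma_k}\,A_ky .$$
Away from $\Gamma$ use $f_k\nu_k$, and patch with a homogeneous partition of unity. ∎

### 3.2. Profiles

Let $\chi_i$ be smooth invariant cutoffs, homogeneous of degree zero, with $\chi_i=0$ where $s_i\le s_*/4$ and $\chi_i=1$ where $s_i\ge s_*/2$. Let $U_1:\mathbb R^7\to T$ be smooth, invariant, and proportional to $\sum\chi_ie^{s_i/2}p_i$ for $r\ge1$. Then $U_1-U_0$ and its gradient are exponentially small in $r$.

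An invariant map belongs to $\mathcal P_q$ if, for large $r$ and up to a Schwartz function on $\mathbb R^7$, it has the form
$$F=F^0(y,\tau)+\sum_k\chi(\sigma_k)F^k(t_k,z).$$
The *junction part* $F^0$ is of class $\mathcal S_q$ in $\tau$, with values in the Schwartz functions of $y$. The *sheet part* $F^k$ is of class $\mathcal S_q$ in $z\in\Sigma_k$, with values in the Schwartz functions of $t$. Each term is understood to be multiplied by a homogeneous cutoff to a thin conical neighborhood of $\Gamma$ or $\Sigma_k$.

These classes obey the following rules.

* Orders add under products, and multiplication by a smooth function of $U_1$ and of elements of $\mathcal P_2$ preserves $\mathcal P_q$.
* An invariant differential operator with coefficients in $\mathcal S_{q'}$ maps $\mathcal P_q$ into $\mathcal P_{q+q'}$. If it has no term of order zero, it maps $U_1$ into $\mathcal P_{q'}$.
* The sheet part of such an expression is found by replacing $U_1$ by $\zeta^k(t)$ and each element of $\mathcal P_q$ by its sheet part.

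To see this, recall that $Y-\zeta^k$ decays exponentially in a sector around the $k$-th ray. Outside that sector, $|t_k|\ge c|y|$ on the support of $\chi(\sigma_k)$. Hence all cross terms, and all terms in which $\chi$ is differentiated, are junction parts.

In a junction part, Taylor's formula lets us replace a symbol by its value on $\Gamma$, at the cost of a term one order better. So leading junction parts can be computed by freezing all symbols on $\Gamma$ and replacing $\Delta$ by $\Delta_y$.

**Proposition 3.2.** *There are a vector field $h\in\mathcal S_1$ and a map $\varphi\in\mathcal P_2$, smooth on $\mathbb R^7$ and with $\sup(|Dh|+|\varphi|)$ as small as we please, such that*
$$\Theta=\mathrm{id}+h,\qquad\bar w=U_1+\varphi,\qquad\bar u=\bar w\circ\Theta$$
*satisfy*
$$|\Delta\bar u-\nabla W(\bar u)|\le C(1+r)^{-8}.\tag{3.2}$$
*The sheet part $\varphi^k$ takes values in $\{u_k=0\}$, and $\bar w_i=0$ where $s_i\le s_*/4$ and $r\ge1$.*

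*Proof.* **1.** Define $\Delta_h$ by $\Delta(F\circ\Theta)=(\Delta_hF)\circ\Theta$, and put
$$\mathcal R(h,\varphi)=\Delta_h(U_1+\varphi)-\nabla W(U_1+\varphi).$$
We say that $\mathcal R$ has *order $q$* if $\mathcal R\in\mathcal P_q$ and $\int\mathcal R^k\cdot\zeta'\,dt\in\mathcal S_{q+1}$ for each $k$.

The residual $\mathcal R(0,0)$ has order $2$. Indeed, near $\Gamma$ it is the drift applied to $Y$, and the $y$-component of the drift vanishes on $\Gamma$. Its sheet parts are $-t\zeta'/(s_is_j)$, and $\int t|\zeta'|^2=0$.

Suppose that $h\in\mathcal S_1$, $\varphi\in\mathcal P_2$, and that $\mathcal R=\mathcal R(h,\varphi)$ has order $q\ge2$. We seek corrections $\hat h\in\mathcal S_{q-1}$ and $\hat\varphi\in\mathcal P_q$. By the chain rule, $\Delta_h-\Delta$ has coefficients in $\mathcal S_2$, and $\Delta_{h+\hat h}-\Delta_h-[\Delta,\hat h\cdot\nabla]$ has coefficients in $\mathcal S_{q+2}$. Therefore
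$$\mathcal R(h+\hat h,\varphi+\hat\varphi)\equiv\mathcal R+[\Delta,\hat h\cdot\nabla]U_1+(\Delta-D^2W(U_1))\hat\varphi\pmod{\mathcal P_{q+2}}.\tag{3.3}$$

**2.** We first treat the sheets. Put $K=\hat h\cdot\nabla t$ and $f_k=K|_{t=0}$. The sheet part of the commutator is
$$2K_t\zeta''+(\Delta K-\hat h\cdot\nabla\Delta t)\zeta'.$$
Expand the coefficients at $t=0$, and use (3.1) together with $\int\zeta''\cdot\zeta'=0$ and $\int2t\zeta''\cdot\zeta'=-c_k$. The integral against $\zeta'$ is then $c_kJf_k$ modulo $\mathcal S_{q+2}$. We therefore require
$$c_kJf_k=-\int\mathcal R^k\cdot\zeta'\,dt.\tag{3.4}$$

By (3.1), the sheet part of the last term in (3.3) is $\mathcal L_k\hat\varphi^k$ modulo $\mathcal S_{q+2}$. Let $\Pi$ be the projection orthogonal to $\zeta'$. Take $\hat\varphi^k$ to be $-\mathcal L_k^{-1}\Pi$ applied to the sheet part of the first two terms. The sheet parts of (3.3) then lie in $\mathcal S_{q+2}$. Since $\mathcal L_k(t\zeta')=2\zeta''$, we have
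$$\hat\varphi^k\equiv-\mathcal L_k^{-1}\Pi\mathcal R^k-K_t(0,z)\,t\zeta'\pmod{\mathcal S_{q+1}}.$$

**3.** Next we treat the junction. Let $A(\tau)$ be the $y$-derivative on $\Gamma$ of the $y$-component of $\hat h$. With coefficients frozen, the commutator is $2A:D^2Y=\mathcal L(Ay\cdot\nabla Y)$. Modulo $\mathcal S_{q+1}$, the junction part $F^0$ of (3.3) is thus the sum of a term in $\mathcal S_q$ that does not depend on $\hat h$ and of
$$\mathcal L\Big(Ay\cdot\nabla Y-\sum_k\chi(\sigma_k)(A\nu_k\cdot\nu_k)\,t_k(\zeta^k)'\Big).$$
Up to a Schwartz function of $y$, the expression in parentheses is $\sum_k\chi(\sigma_k)(\partial_{\sigma_k}f_k)|_\Gamma\,\sigma_k(\zeta^k)'$. Green's formula gives
$$\int F^0\cdot\nabla Y\,dy\equiv\sum_kc_k(\partial_{\sigma_k}f_k)\nu_k-\mathcal F\pmod{\mathcal S_{q+1}},$$
with $\mathcal F\in\mathcal S_q$ independent of $\hat h$.

By Lemma 3.1 we can choose $\hat h$ so that (3.4) holds and the right side vanishes. After removing from $F^0$ a term in $\mathcal S_{q+1}$, we solve $\mathcal L\phi=-F^0$ for each $\tau$ by Lemma 2.2. We add $\phi$ to $\hat\varphi$, extending the coefficients $\alpha_k(\tau)$ to $\Sigma_k$ as $\alpha_k(|z|)$. This changes the sheet parts of (3.3) only by terms in $\mathcal S_{q+2}$. The new residual has order $q+1$.

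**4.** We stop at order $9$, and multiply $h$ and $\varphi$ by $\chi(r/R_0-1)$ with $R_0$ large. Near the arc $\zeta^k$ the potential is even in $u_k$, so all sheet parts produced above lie in $\{u_k=0\}$. The last assertion follows from this and from the supports of the cutoffs. ∎

## 4. The lower bound and the entire solution

Let $w:\mathbb R^7\to\mathbb R^3$ be Lipschitz, with $|w|\le5$ and $w=U_0$ outside a compact set. Put $\rho_i=w_i^2/|w|^2$, with $\rho_i=\frac13$ where $w=0$, and put $\bar\rho_i=U_{0,i}^2$. With $\mathsf h(a,b)=a\log(a/b)-a+b$, define
$$H_i=\mathsf h(\rho_i,\bar\rho_i),\qquad H=\sum_iH_i,\qquad N=\sum_i\frac{H_i}{4s_is_*},\qquad N'=r^{-7/4}H\,\mathbf 1_{\{d^*\le\sqrt r\}},$$
$$D=|\mathbf e(w)|^2+\operatorname{dist}(w,T)^2,\qquad\mathcal E(w)=\int\tfrac12|\mathbf e(w)|^2+V(w).$$
The following Hardy inequality is proved in Section 5.

**Proposition 4.1.** *If $\Lambda$ is large enough, there are $\theta,C>0$ such that for all such $w$,*
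$$(1+\theta)\int N\le\mathcal E(w)+C,\qquad\int(N'+D)\le C\mathcal E(w)+C.$$

We record two pointwise facts. Since $\mathsf h(a,b)\ge(\sqrt a-\sqrt b)^2$,
$$|w-U_0|^2\le C(H+D).\tag{4.1}$$
Put $\ell=r^{1/20}$. For fixed $c>0$,
$$\rho_id_i\le(1+o(1))H_i+O(r^{-\infty})\qquad\text{where }d_i\ge c\ell.\tag{4.2}$$
This follows from $\log\bar\rho_i\le-d_i$ if $\rho_i\ge e^{-\sqrt\ell}$, and is immediate otherwise. Here and below, $o(1)$ and $O(\cdot)$ refer to $r\to\infty$ and are uniform in $w$.

### 4.1. Proof of Theorem 1.3

Let $\bar u$ be given by Proposition 3.2. Define $\phi$ and $w$ by
$$u=(\bar w+\phi)\circ\Theta,\qquad w=U_0+\phi .$$
Call a quantity *admissible* if it is bounded in absolute value by
$$o(1)(N+N'+D)+O(r^{-\infty})\sum_i s_i^{-1}.$$
For example, $o(r^{-2})|\phi|^2$ is admissible by (4.1).

**1.** We begin by expanding the energy. Write $F^{[2]}=F(\bar w+\phi)-F(\bar w)-DF(\bar w)\phi$, and let $\bar{\mathbf e}=\mathbf e(\bar u)\circ\Theta^{-1}$. Equivariance gives
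$$s_i\circ\Theta=s_i(1+O(r^{-2+\epsilon})),\qquad(\nabla s_i)\circ\Theta=\nabla s_i .$$
By Proposition 3.2, for all $\epsilon>0$ and $l\geq0$,
$$|\bar w-U_0|+|\bar{\mathbf e}|\le Cr^{-2+\epsilon}(1+\operatorname{dist}(x,\Sigma))^{-l},\qquad|\bar w_i|\le C(1+d_i)^{-l}.\tag{4.3}$$

The part of $E(u)-E(\bar u)$ that is linear in $u-\bar u$ is bounded, by (3.2). We compute the remainder from (2.3), integrate its last term by parts, and change variables by $\Theta$. With $\mathcal J=\det D\Theta^{-1}$, the remainder is
$$\int\Big(\tfrac12|\mathbf e(u)\circ\Theta^{-1}-\bar{\mathbf e}|^2+V^{[2]}-\bar{\mathbf e}:M^{[2]}-\sum_i\frac{\psi_i^{[2]}}{s_i\circ\Theta^{-1}}\Big)\mathcal J .$$

Because $\mathbf e(U_0)=0$, the matrix in the first term differs from $\mathbf e(w)\,(D\Theta\circ\Theta^{-1})$ by $O(r^{-2+\epsilon})|\phi|$. Also $\sum\psi_i^{[2]}\le0$, since $\sum\psi_i$ attains its maximum $\frac14$ at $\bar w$. Hence, for any given $\eta>0$, if $\sup|Dh|$ is small enough,
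$$E(u,B_R)-E(\bar u,B_R)\ge(1-\eta)\mathcal E(w)+\int Z-C\int(1+r)^{-3}|\phi|^2-C,\tag{4.4}$$
where
$$Z=\mathcal J\Big(V^{[2]}-V(U_0+\phi)-\bar{\mathbf e}:M^{[2]}-\sum_i\mu_i\psi_i^{[2]}\Big),$$
$$\mu_i=\frac1{s_i\circ\Theta^{-1}}-\frac1{s_*}=\frac{d_i+O(r^{-1+\epsilon})}{s_is_*}.$$
We will show that $Z\ge-N$ up to admissible errors, either pointwise or after integration across a sheet.

**2.** Suppose that $d_i\ge c\ell$. Then $\bar w_i$ and $U_{0,i}$ are $O(r^{-\infty})$. Since $0<\omega(w)\le|w|^{-2}$, it follows that $\psi_i^{[2]}\le(\frac14+o(1))\rho_i+O(r^{-\infty})$. By (4.2),
$$\mathcal J\mu_i\psi_i^{[2]}\le\frac{H_i}{4s_is_*}+\text{admissible}.\tag{4.5}$$
Since $V$ and $\nabla V$ vanish on $T$, the first three terms of $Z$ add up to $O(|\bar w-U_0|+|\bar{\mathbf e}|)|\phi|^2$.

A *slice* is a segment $\{z+t\nu(z):|t|\le|z|^{1/20}\}$ with $z\in\Sigma_k$, $|z|$ large, and $d_k(z)\ge\frac12\sqrt{|z|}$. Distinct slices are disjoint. Consider a point on no slice, with $r$ large.

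If $d^*\le\sqrt r$, we use (4.5) for the indices with $d_i\ge\ell$. The remaining terms of $Z$ are $O(\ell r^{-2})|\phi|^2$. This is admissible by (4.1), because $\ell r^{-2}=o(r^{-7/4})$.

If $d^*>\sqrt r$, then two indices satisfy $d_i\ge c\ell$, and we use (4.5) for both. By (4.3), the remaining terms are $O(r^{-3+\epsilon})|\phi|^2$.

In both cases $Z\ge-N$ up to an admissible error.

**3.** Now fix a slice, and evaluate $r$, $\ell$ and $s=s_*$ at its foot $z$. Integrals and $L^2$ norms in Steps 3 and 4 are over $|t|\le\ell$. On the slice, $U_0=\zeta+O(e^{-c\sqrt r})$.

The term of $Z$ with index $k$ is covered by (4.5). Let $Z'(\phi)$ be the sum of the other terms. As a function of $\phi$ it vanishes to second order at $0$, and its derivatives are $O(\ell r^{-2})$. For $v\in T$ put
$$\mathsf H(v)=\mathsf h(v_i^2,\zeta_i^2)+\mathsf h(v_j^2,\zeta_j^2).$$

We first examine translates. For $g\in[-\infty,\infty]$ let $\zeta_g=\zeta(\cdot+g)$, $\phi_g=\zeta_g-\zeta$, and
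$$I(g)=\int Z'(\phi_g)+\frac{\mathsf H(\zeta_g)}{4s^2}\,dt .$$
In terms of (2.3), the approximate equation (3.2) reads
$$\operatorname{div}\mathbf e(\bar u)=-DM(\bar u)^{T}\mathbf e(\bar u)+\nabla V(\bar u)-\sum_l b_l(\bar u)/s_l+O(r^{-8}).$$

Near the slice, $\bar w=\zeta(t)+\varphi^k(t,z)$ up to rapidly decaying terms. Moreover $b_k(\bar w)$ is rapidly decaying, and vanishes near $\{s_k=0\}$. So the derivatives of $\bar{\mathbf e}$ in directions orthogonal to $\nu$ are $O(r^{-3+\epsilon})$. Put $\mathbf q=\bar{\mathbf e}\nu$. Since $\sum b_l(\bar w)=0$, the equation shows that the linear terms in the three Taylor remainders of $Z'$ add up to $-\mathbf q'\cdot\phi+O(r^{-3+\epsilon})$.

Next, $M(\zeta_g)-M(\zeta)=\phi_g'\otimes\nu$. The values of $V$ at $\bar w$, $\bar w+\phi_g$ and $U_0+\phi_g$ are $O(r^{-4+\epsilon})$. Therefore
$$Z'(\phi_g)=-(\mathbf q\cdot\phi_g)'-\frac1{4s^2}\sum_{l=i,j}d_l(\zeta_{g,l}^2-\zeta_l^2)+O(\ell^2r^{-3}).$$
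The first term integrates to $O(r^{-\infty})$ by (4.3).

With $\mathrm{Ent}(v)=-\sum_l v_l^2\log v_l^2$, we have the identity
$$\mathsf H(\zeta_g)=\sum_{l=i,j}d_l(\zeta_{g,l}^2-\zeta_l^2)+\mathrm{Ent}(\zeta)-\mathrm{Ent}(\zeta_g).$$
The function $\mathrm{Ent}(\zeta(t))$ is even and decreasing in $|t|$, so $\int\mathrm{Ent}(\zeta)\ge\int\mathrm{Ent}(\zeta_g)$. We conclude that $I(g)\ge-C\ell^3r^{-3}$ for all $g$.

We need a version of this bound that is quadratic in $g$. We have $I(0)=I'(0)=0$, and $|I'''|\le C\ell^2r^{-2}$ on $[-1,1]$. Evaluating at $g=r^{-1/3}$ gives $I''(0)\ge-C\ell^3r^{-7/3}$. Use Taylor's formula for $|g|\le r^{-1/3}$ and the previous bound for other $g$. This yields
$$I(g)\ge-C\ell^3r^{-7/3}\min(g^2,1)\ge-C\ell^3r^{-7/3}\|\phi_g\|^2.\tag{4.6}$$

**4.** Let $\Xi=\int(D+\rho_k)\,dt$. We claim that on almost every slice there is a $g$ with
$$\|w-\zeta_g\|^2\le C\ell^2\Xi .\tag{4.7}$$

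The squared distance from $w$ to the arc $T\cap\{u_k=0\}$ is at most $C(D+\rho_k)$. Extend the angle $\vartheta$ smoothly from this arc to $\mathbb R^3$, compose it with $w$, and truncate to $[0,\pi/2]$. Since $w'=M(w)\nu+\mathbf e(w)\nu$, the resulting function satisfies
$$\vartheta'=c_k\sin2\vartheta+f,\qquad\|f\|^2\le C\Xi.$$

Choose $t_0$ with $\vartheta(t_0)=\pi/4$ if possible. Otherwise take $t_0=-\ell$ if $\vartheta>\pi/4$, and $t_0=\ell$ if $\vartheta<\pi/4$. Let $\vartheta_g$ be the solution with $f=0$ that agrees with $\vartheta$ at $t_0$. It suffices to show that $|\vartheta-\vartheta_g|\le C\|f\|_{L^1}$, and we may assume $\|f\|_{L^1}\le\pi/8$.

For $t>t_0$ we then have $\vartheta\ge\pi/8$, while $\vartheta_g\ge3\pi/8$ after a bounded time. From that time on, the cosine in
$$\sin2\vartheta-\sin2\vartheta_g=2\cos(\vartheta+\vartheta_g)\sin(\vartheta-\vartheta_g)$$
is nonpositive. Gronwall's inequality gives the bound. The case $t<t_0$ is symmetric, and (4.7) follows.

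For $a\in[0,1]$ and $b\in(0,1]$,
$$|\partial_a\mathsf h(a^2,b^2)|=4a|\log(a/b)|\le4|a-b|\,(1+\log(1/b)).$$
Also $|\sqrt{\rho_l}-w_l|\le C\operatorname{dist}(w,T)$, and $\log(1/\zeta_l)\le C\ell$ for $l=i,j$. By (4.7), the integral of $Z'(\phi)+(H_i+H_j)/4s^2$ therefore differs from $I(g)$ by at most
$$C\ell r^{-2}\big(\ell\,\Xi^{1/2}\|\phi\|+\ell^2\Xi\big)+O(r^{-\infty}).$$
Together with (4.6) and $\ell^4\le r^{1/3}$, this gives
$$\int Z'(\phi)+\frac{H_i+H_j}{4s^2}\,dt\ge-Cr^{-2}\int\big(\ell^{-1}|\phi|^2+\ell^5D+\ell^5\rho_k\big)\,dt-O(r^{-\infty}).$$

By (4.2), $\ell^5\rho_k\le Cr^{-1/4}H_k+O(r^{-\infty})$. So the right side is the integral of an admissible quantity. Replacing $s^2$ by $s_ls_*$, and $dt\,dz$ by $dx$, introduces factors $1+O(\ell/r)$ and hence only admissible errors.

**5.** On bounded sets, $|Z|\le C(1+\sum_i s_i^{-1})$, which is integrable. Steps 2–4 thus give, for every $\eta>0$,
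$$\int Z-C\int(1+r)^{-3}|\phi|^2\ge-\int N-\eta\int(N+N'+D)-C_\eta .$$
Insert this in (4.4), apply Proposition 4.1, and take $\eta$ small. We obtain
$$E(u,B_R)-E(\bar u,B_R)\ge c\,\mathcal E(w)-C\ge c'\int(N+D)-C.$$

Let $\mathsf m$ be the weight in (1.3), and let $r\ge1$. Where $\operatorname{dist}(x,\Sigma)\le\sqrt r$, (4.1) gives $\mathsf m|\phi|^2\le C(N+D)$. Elsewhere, two indices $j,k$ satisfy $d_j,d_k\ge c\operatorname{dist}(x,\Sigma)$, and
$$|\phi|^2\le C(\rho_j+\rho_k+D)+O(r^{-\infty}).$$
Then (4.2) gives the same bound up to $O(r^{-\infty})$. Since $\mathsf m\circ\Theta$ is comparable to $\mathsf m$, (1.3) follows. ∎

### 4.2. Proof of Theorem 1.1

**1.** Let $u_R$ minimize $E(\cdot,B_R)$ among all $H^1$ maps with boundary values $\bar u$. By radial truncation and (H2) we may assume $|u_R|\le2$. Then $u_R$ is smooth up to the boundary.

We may also assume that $u_R$ is invariant, by a slicing argument familiar from the equivariant Plateau problem (compare [16]). For $\xi\in S^1\times S^1\times S^2$, the map
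$$x\mapsto u_R(|x_1|\xi_1,|x_2|\xi_2,|x_3|\xi_3)$$
is an invariant competitor. The average of its energy over $\xi$ is at most $E(u_R,B_R)$, so one of these maps is a minimizer.

By elliptic estimates, a subsequence of $u_R$ converges in $C^2_{loc}$ to an invariant solution $U$ with $|U|\le2$ and bounded gradient. Let $v$ be a competitor for $U$ on a compact set. After truncation we may assume $|v|\le2$. Comparing $u_R$ with $u_R+v-U$ and letting $R\to\infty$ shows that $U$ is a local minimizer.

**2.** Since $E(u_R,B_R)\le E(\bar u,B_R)$, Theorem 1.3 and Fatou's lemma give
$$\int\mathsf m\,|U-\bar u|^2<\infty.\tag{4.8}$$

Suppose $|U-\bar u|\ge\epsilon$ at a distant point $x$. Then $|U-\bar u|\ge\epsilon/2$ on a tube of radius $c\epsilon$ around the orbit of $x$. If two of the $s_i$ exceed $s_*/2$, the tube has volume at least $c(\epsilon)r^2$, and $\mathsf m\ge cr^{-2}$ on it. Otherwise its volume is at least $c(\epsilon)r$, and $\mathsf m\ge cr^{-1}$ on it. In either case the tube contributes at least $c(\epsilon)$ to (4.8), which is impossible for large $r$. This proves (1.2), and with it the convergence of the blowdowns.

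If $U$ were invariant in a direction $a$, then $a\cdot\nabla(s_i-s_j)$ would vanish on every sheet. Rotating the three factors independently gives $a=0$.

**3.** In the first step ($q=2$) of Proposition 3.2 we may add $\lambda h^0$ to $\hat h$, where $h^0$ is the field of Lemma 3.1. All later corrections to $h$ lie in $\mathcal S_2$. The resulting maps therefore satisfy
$$\bar u^\lambda-\bar u^{\lambda'}=(\lambda-\lambda')\,h^0\cdot\nabla U_1+O(r^{-2+\epsilon}).$$
The sheets have dimension six and $\gamma>-2$. Hence $\int\mathsf m|\bar u^\lambda-\bar u^{\lambda'}|^2=\infty$ for $\lambda\ne\lambda'$. By (4.8), the corresponding minimizers $U^\lambda$ are distinct. ∎

## 5. The partitioning problem: Calibration and averaging

It remains to prove Proposition 4.1. Functions $\eta_i^l$ of $(s_1,s_2,s_3)$ define vector fields $\eta_i=\sum_l\eta_i^l\,m_l\nabla s_l$. These satisfy
$$|\eta_i|^2=\sum_lm_l(\eta_i^l)^2,\qquad\eta_i\cdot\nabla s_l=\eta_i^l,\qquad\operatorname{div}\eta_i=\sum_l\Big(\frac{\partial\eta_i^l}{\partial s_l}+\frac{m_l\eta_i^l}{s_l}\Big).\tag{5.1}$$

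**Lemma 5.1.** *There are $\theta\in(0,1)$ and locally Lipschitz functions $\eta_i^l\le0$ on $[0,\infty)^3\setminus\{0\}$, homogeneous of degree zero and vanishing where $s_i=s_*$, such that*
$$|\eta_i-\eta_j|^2+2(\eta_i-\eta_j)\cdot\nabla(s_i-s_j)\le0,\tag{5.2}$$
$$-\operatorname{div}\eta_i\ge(1+3\theta)\frac{d_i}{s_is_*}+\frac{\theta\,d_i}{s_*^{3/2}(d^*)^{1/2}},\qquad-m_i\eta_i^i\ge(1+3\theta)\frac{d_i^2}{s_*^2}.\tag{5.3}$$

*Proof.* **1.** We define $\eta_i$ on the region $s_j=s_*$. Put $\alpha=s_i/s_j$, $\beta=s_k/s_j$ and $z=1-\alpha^2$, and set
$$\eta_i^i=\frac{a-1}{m_i},\qquad\eta_i^j=-P,\qquad\eta_i^k=-Q,$$
$$P=b+f(1-\beta^2),\qquad Q=\beta\big(b-g(1-\beta^2)\big).$$
Here $a,b,f,g$ are the following functions of $\alpha$.

| $(m_i,m_j,m_k)$ | $a$ | $b$ | $f$ | $g$ |
|---|---|---|---|---|
| $(1,2,1)$ | $\alpha(1+z/6)$ | $z/3-z^2/60$ | $z^2/30$ | $z(1-z)/30$ |
| $(1,1,2)$ | $\alpha(1+z/6)$ | $z/3-z^2/60$ | $z^2/15$ | $z(1-z)/30$ |
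| $(2,1,1)$ | $\alpha$ | $z/4-3z^2/40$ | $z^2/40$ | $z/40$ |

The field vanishes at $\alpha=1$. At $\beta=1$ we have $P=Q=b$, and $a,b$ depend only on $m_i$. So the definitions on the different regions match continuously. We also have
$$\beta z/10\le Q\le P\le z,\qquad(1-\alpha)^2\le1-a\le z.$$

**2.** With primes denoting $d/d\alpha$, (5.1) gives
$$s_j\operatorname{div}\eta_i=1-\frac1\alpha+(1-\beta^2)A_0+\beta^2A_1,$$
where
$$A=\frac{a'}{m_i}+\frac a\alpha-(1+m_j+m_k)b+\alpha b'-1,$$
$$A_0=A+\alpha f'-m_jf+(1+m_k)g,\qquad A_1=A-2f-2g.$$
Using $\alpha\,d/d\alpha=-2(1-z)\,d/dz$, we find that in the three rows $(A,A_0,A_1)$ equals
$$\Big(\frac z{15},0,0\Big),\qquad\Big(\frac z{15},-\frac{z(1-z)}{10},-\frac{z^2}{15}\Big),\qquad\Big(\frac z{20}-\frac{3z^2}{40},0,-\frac{z^2}8\Big).$$
Hence $-\operatorname{div}\eta_i\ge d_i/(s_is_*)$.

**3.** Since $Q\le P$, for $l=j,k$ we have
$$|\eta_i|^2+2\eta_i\cdot\nabla(s_i-s_l)\le\mathcal B:=\frac{a^2-1}{m_i}+m_jP^2+m_kQ^2+2P .$$
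The function $\mathcal B$ is convex in $\beta^2$, because $0\le g\le b$. So it suffices to bound it at $\beta=0$ and $\beta=1$.

In the first two rows $a^2-1\le-\frac23z-\frac{11}{36}z^2$, and in the third $a^2-1=-z$. At $\beta=0$, the ratio $\mathcal B/z^2$ is therefore at most
$$-\tfrac{11}{36}+2\big(\tfrac7{20}\big)^2+\tfrac1{30},\qquad-\tfrac{11}{36}+\big(\tfrac{23}{60}\big)^2+\tfrac1{10},\qquad\tfrac1{16}-\tfrac1{10},$$
respectively. At $\beta=1$ it is at most $-\frac{11}{36}+\frac13-\frac1{30}$ in the first two rows, and at most $\frac18-\frac3{20}$ in the third. Thus $\mathcal B\le-z^2/180$ throughout.

**4.** We now use this slack. For small $\theta'>0$, replace $Q$ by
$$Q-\theta'z\beta\big(\sqrt{1-\beta^2+z}-\sqrt z\big).$$
This function is still Lipschitz and nonnegative, it is unchanged at $\beta=1$, and $\mathcal B$ does not increase. The change in $s_j\operatorname{div}\eta_i$ is at most
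$$\theta'z\big(4-(1-\beta^2+z)^{-1/2}\big).$$
We have $1-\alpha\le z\le2(\alpha^{-1}-1)$ and $1-\beta^2+z\le4d^*/s_*$. Hence
$$-\operatorname{div}\eta_i\ge(1-8\theta')\frac{d_i}{s_is_*}+\frac{\theta'd_i}{2s_*^{3/2}(d^*)^{1/2}}.$$

Since $|\eta_i|\le Cz$, we may multiply all the fields by a number greater than $1$, independent of $\theta'$, and keep
$$|\eta_i|^2+2\eta_i\cdot\nabla(s_i-s_l)\le0\qquad(l\ne i).$$
Choosing $\theta'$ and then $\theta$ small gives (5.3). All the $\eta_i^l$ are nonpositive, so $\eta_i\cdot\eta_j\ge0$. Adding the last inequality for $(i,j)$ and $(j,i)$ gives (5.2). ∎

**Remark 5.2.** The fields $\frac14(\nabla s_i+\eta_i)$ form a paired sub-calibration of $(S_1,S_2,S_3)$ for the perimeter with weights $c_{ij}$. Each sheet lies in the product of an unstable Lawson cone with a Euclidean space. The third phase cuts away the part of this product where its curvature is large.

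**Proof of Proposition 4.1.**

**1.** We first translate the calibration. For $G\in[0,\infty)^3$, let $\eta_i^G$ be the field with components $\eta_i^l(s+G)$. A tilde will denote evaluation at $s+G$. Inequality (5.2) still holds for these fields.

In the divergence formula (5.1), the denominators remain $s_l$ rather than $\tilde s_l$. Since $\eta_i^l\le0$, this only lowers the divergence. We keep this gain for $l=i$ and use both parts of (5.3), obtaining
$$-\operatorname{div}\eta_i^G\ge F_i^G:=(1+3\theta)\frac{\tilde d_i}{s_i\tilde s_*}\Big(1-\frac{G_i}{\tilde s_*}\Big)+\frac{\theta\,\tilde d_i}{\tilde s_*^{3/2}(\tilde d^*)^{1/2}}\ge0.\tag{5.4}$$

**2.** Take three independent random variables with distribution function $\exp(-e^{-t})$, and subtract their minimum to obtain $G$. Assume for now that all $w_i>0$. Put $v_i=\log w_i^2$, and let $\iota(x)$ be the index maximizing $v_i(x)+G_i$.

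Before the subtraction, this maximum has mean $\log\sum_i e^{v_i}$ plus a constant. Consequently $\mathbb P(\iota=i)=\rho_i$ and
$$\mathbb E\,\tilde d_\iota=\log\sum_i e^{s_i}-\log\sum_i e^{v_i}+\sum_i\rho_i(v_i-s_i)=H.\tag{5.5}$$

Let $\Sigma_{ij}^G=\{v_i+G_i=v_j+G_j>v_k+G_k\}$, and let $\mathsf p$ be the joint density of $(G_j-G_i,G_k-G_i)$. Differentiating $\mathbb P(\iota=i)=\rho_i$ with respect to $v_j$ gives
$$\int_{-\infty}^{v_i-v_k}\mathsf p(v_i-v_j,\beta)\,d\beta=\rho_i\rho_j.$$
So for Borel $f\ge0$, the coarea formula yields
$$\mathbb E\int_{\Sigma^G_{ij}}f\,d\mathcal H^6=\int f\rho_i\rho_j|\nabla(v_i-v_j)|\,dx.\tag{5.6}$$

Let $\kappa$ be a Lipschitz function with values in $[0,1]$, constant outside a compact set. Apply the divergence theorem to $\kappa\eta_i^G$ on $\{\iota=i\}$. For almost every $G$ these sets have locally finite perimeter, and triple ties are $\mathcal H^6$-null. Outside a compact set, $\eta_i^G$ vanishes on $\{\iota=i\}$. The fields are bounded, have locally integrable divergence, and are locally Lipschitz off subspaces of codimension at least two. Thus
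$$\int\kappa F_\iota^G\le C\int|\nabla\kappa|+\sum_{i<j}\int_{\Sigma_{ij}^G}\kappa\,(\eta_i^G-\eta_j^G)\cdot\frac{\nabla(v_i-v_j)}{|\nabla(v_i-v_j)|}\,d\mathcal H^6 .$$
By (5.2) and Young's inequality,
$$2(\eta_i^G-\eta_j^G)\cdot\nabla(v_i-v_j)\le|\nabla(v_i-v_j)-\nabla(s_i-s_j)|^2.$$
Take expectations and use (5.6), (2.4) and (2.2). We obtain
$$\frac14\int\kappa\,\mathbb EF_\iota^G\le\frac12\int\kappa|\mathbf e(\hat w)|^2+C\int|\nabla\kappa|.\tag{5.7}$$

**3.** We bound the left side from below at points where $r$ is large. Let $\Omega=\{\max_l G_l\le r^{1/4}\}$ and $K_i=\mathbb E[\mathbf 1_\Omega\mathbf 1_{\{\iota=i\}}\tilde d_i]$. The law of $G$ has exponential tails, so (5.5) gives $\sum K_i=H-O(r^{-\infty})$.

If $d_i\ge\sqrt r$, then
$$K_i\ge\rho_i(d_i-r^{1/4})-O(r^{-\infty})\ge(1-o(1))H_i-O(r^{-\infty}),$$
because $H_i\le\rho_i(d_i+\log3)+e^{-d_i}$. If $d_i\le\sqrt r$, then $s_i=(1+o(1))s_*$. Write $s_i^{-1}=s_*^{-1}+(s_i^{-1}-s_*^{-1})$, and discard the second summand when $d_i\le\sqrt r$. From (5.4) we get, for large $r$,
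$$\tfrac14\mathbb EF_\iota^G\ge(1+2\theta)N+cN'-O(r^{-\infty})\sum_i s_i^{-1}.$$
On bounded sets $N+N'$ has an integrable bound independent of $w$. Therefore (5.7) becomes
$$\int\kappa\big((1+2\theta)N+cN'\big)\le\frac12\int\kappa|\mathbf e(\hat w)|^2+C\int|\nabla\kappa|+C.\tag{5.8}$$

**4.** For a general $w$, put $\varrho=|w|$ and $\kappa=(1-(\varrho-1)^2/\epsilon_0^2)_+$, with $\epsilon_0\le\frac12$. Apply (5.8), with this $\kappa$, to the map with components $\max(|w_i|,\epsilon U_{0,i})$, and let $\epsilon\to0$. The gradients converge boundedly almost everywhere, and $|\mathbf e(\hat w)|$ is unaffected by taking absolute values of components. So (5.8) holds for $w$.

For $r\ge1$ we have $N+N'\le C\sum_i s_i^{-1}$. Moreover $1-\kappa\le C(\varrho-1)^2$, and
$$\int\frac{(\varrho-1)^2}{s_i}=\int(\varrho-1)^2\Delta s_i\le2\int|\varrho-1||\nabla\varrho|.$$
Hence
$$\int(1+2\theta)N+cN'\le\frac12\int\kappa|\mathbf e(\hat w)|^2+C\int|\varrho-1||\nabla\varrho|+C.$$

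By (2.4), $|\mathbf e(\hat w)|\le\varrho^{-1}|\mathbf e(w)|+C|\varrho-1|$ where $\kappa>0$. Also $|\nabla\varrho|\le|\mathbf e(w)|+C|\varrho-1|$ everywhere. For small $\epsilon_0$, the right side is thus at most
$$\Big(1+\frac\theta2\Big)\int\frac12|\mathbf e(w)|^2+C_1\int(\varrho-1)^2+C,$$
with $C_1$ independent of $\Lambda$. We now fix $\Lambda\ge\max(1,C_1)$. Since $V\ge\Lambda(\varrho-1)^2$ and $(1+2\theta)/(1+\theta/2)\ge1+\theta$, the asserted bounds on $\int N$ and $\int N'$ follow.

**5.** To bound $\int D$, it remains to control the negative parts $w_i^-$, which have compact support. On $\{w_i<0\}$ we have
$$w_i\,\partial_i\psi_i(w)\ge cw_i^2-CV(w).$$
Indeed, the left side equals $w_i^2(1-\rho_i)/(2|w|^2)$ for $|w|\ge\frac12$, and on this set $V$ is bounded below by a positive constant where $|w|\le\frac12$ or $\rho_i\ge\frac12$.

Since $\nabla w_i\cdot\nabla s_i=(\mathbf e(w)\nabla s_i)_i+\partial_i\psi_i(w)/m_i$, it follows that
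$$0\ge-\int\frac{(w_i^-)^2}{s_i}=\int\nabla(w_i^-)^2\cdot\nabla s_i\ge\int c(w_i^-)^2-Cw_i^-|\mathbf e(w)|-CV(w).$$
Thus $\int(w_i^-)^2\le C\mathcal E(w)$. Finally,
$$\operatorname{dist}(w,T)^2\le C(\varrho-1)^2+C\sum_i(w_i^-)^2,$$
so $\int D\le C\mathcal E(w)$. ∎

## References

1. S. Alama, L. Bronsard, C. Gui, Stationary layered solutions in $\mathbb R^2$ for an Allen–Cahn system with multiple well potential, *Calc. Var. PDE* 5 (1997).
2. N. Alikakos, G. Fusco, Z. Geng, On the planar four-junction solution to a vector-valued Allen–Cahn system, arXiv:2611.20042.
3. N. Alikakos, Z. Geng, On the triple junction problem on the plane without symmetry hypotheses, arXiv:2210.17134.
4. S. Baldo, Minimal interface criterion for phase transitions in mixtures of Cahn–Hilliard fluids, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 7 (1990).
5. K. Brakke, Minimal cones on hypercubes, *J. Geom. Anal.* 1 (1991).
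6. L. Bronsard, C. Gui, M. Schatzman, A three-layered minimizer in $\mathbb R^2$ for a variational problem with a symmetric three-well potential, *Comm. Pure Appl. Math.* 49 (1996).
7. N. Buchbinder, J. Naor, R. Schwartz, Simplex partitioning via exponential clocks and the multiway cut problem, *Proc. STOC* (2013).
8. G. De Philippis, E. Paolini, A short proof of the minimality of Simons cone, *Rend. Semin. Mat. Univ. Padova* 121 (2009).
9. M. Eto, Y. Isozumi, M. Nitta, K. Ohashi, N. Sakai, Webs of walls, arXiv:hep-th/0506135.
10. B. Firester, R. Tsiamis, Y. Wang, Area-minimizing capillary cones, arXiv:2601.18794.
11. J. Fischer, A. Marveggio, Quantitative convergence of the vectorial Allen–Cahn equation towards multiphase mean curvature flow, *Ann. Inst. H. Poincaré C* 41 (2024).
12. Z. Geng, Uniqueness of the blow-down limit for triple junction problem, arXiv:2404.02859.
13. Z. Geng, Classification of minimizing solutions to a two-dimensional Allen–Cahn system, arXiv:2607.19671.
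14. C. Gui, M. Schatzman, Symmetric quadruple phase transitions, *Indiana Univ. Math. J.* 57 (2008).
15. G. Lawlor, F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, *Pacific J. Math.* 166 (1994).
16. H. B. Lawson, The equivariant Plateau problem and interior regularity, *Trans. Amer. Math. Soc.* 173 (1972).
17. Y. Liu, K. Wang, J. Wei, Global minimizers of the Allen–Cahn equation in dimension $n\ge8$, *J. Math. Pures Appl.* 108 (2017).
18. D. McFadden, Conditional logit analysis of qualitative choice behavior, in *Frontiers in Econometrics*, Academic Press, 1974.
19. G. Palatucci, A singular Lawson cone minimizing the fractional perimeter in dimension seven, arXiv:2611.33496.
20. F. Pacard, J. Wei, Stable solutions of the Allen–Cahn equation in dimension 8 and minimal cones, *J. Funct. Anal.* 264 (2013).
21. É. Sandier, P. Sternberg, Allen–Cahn solutions with triple junction structure at infinity, arXiv:2305.13474.
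22. O. Savin, Regularity of flat level sets in phase transitions, *Ann. of Math.* 169 (2009).
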